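\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\Ac{\mathcal{A}}
\def\Bc{\mathcal{B}}
\def\Cc{\mathcal{C}}
\def\Fc{\mathcal{F}}
\def\Ic{\mathcal{I}}
\def\Oc{\mathcal{O}}
\def\Rc{\mathcal{R}}
\def\eps{\varepsilon}
\def\ind{\mathbf{1}}
\def\ii{\mathrm{i}}
\def\ee{\mathrm{e}}
\def\feq{f_{\rm eq}}
\def\avg#1{\langle #1\rangle}

\title{\bf Existence of quasi-periodic superpositions of BGK waves:\\
KAM tori in the self-consistent Vlasov--Poisson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider the problem of the nonlinear superposition of undamped
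electrostatic waves in the one-dimensional Vlasov--Poisson system. A
quasi-periodic electric field is preassigned and inserted in the
equation of motion of a single electron. The KAM tori of this
restricted model are then used as level sets of the distribution
function, and the field is corrected until it is self-consistent. For
any number of waves, any wave numbers and almost all frequencies, we
obtain exact quasi-periodic solutions whose field is, at leading order,
the sum of the prescribed waves. For two waves it is enough that the
phase velocities are different; in particular, there are standing waves
of every period. The distribution functions are nonnegative and
Lipschitz. For all times they stay arbitrarily close to any given
homogeneous equilibrium, for instance a Maxwellian, in $W^{\sigma,p}$
with $\sigma<1+1/p$. For $p=2$ the exponent $3/2$ cannot be increased.
\end{abstract}

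%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{sec:intro}

The long-time behaviour of small oscillations in a collisionless plasma
is a classical problem of kinetic theory. The basic model is the
Vlasov--Poisson system for electrons on a fixed ion background,
\begin{equation}
\label{VP}
\partial_t f+v\,\partial_x f+\mathsf E\,\partial_v f=0\,,\qquad
\partial_x\mathsf E=\int_\R f\,dv-1\,,\qquad \int_\T\mathsf E\,dx=0\,,
\end{equation}
where $x\in\T=\R/2\pi\Z$, $v\in\R$, and $\mathsf E$ is the force acting
on an electron.\footnote{Any other spatial period is reduced to $2\pi$
by rescaling $x$ and $v$ by the same factor.} Every probability density
$\feq(v)$ is an equilibrium. If it is linearly stable, and both it and
the small perturbation are very regular, then the field decays to zero.
This is nonlinear Landau damping (see~\cite{MV}, and~\cite{Bed} for the
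obstructions met in Sobolev spaces). On the other hand, \eqref{VP} has
the undamped travelling waves of Bernstein, Greene and
Kruskal~\cite{BGK} (hereafter, BGK waves), whose amplitude can be
arbitrarily small~\cite{HD}. Lin and Zeng~\cite{LZ} proved that BGK
waves of any speed exist in every $W^{\sigma,p}$ neighbourhood of an
equilibrium when $\sigma<1+1/p$. They also proved that, for
$\sigma>3/2$, a solution staying for all $t\in\R$ in a small $H^\sigma$
neighbourhood of a Penrose stable equilibrium has $\mathsf E\equiv0$.

A single travelling wave is not what simulations usually show when
damping fails. The final state looks instead like a sum of waves with
different speeds, typically two counter-propagating ones
(see~\cite{DZ,Man}). Buchanan and Dorning~\cite{BD1,BD2} therefore
proposed a {\it nonlinear superposition principle} for small BGK waves,
and supported it with approximate solutions obtained by perturbation
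theory (see also~\cite{LD}). The passage to exact solutions meets a
serious obstacle. In one wave the motion of an electron is integrable,
and $f$ can be taken as a function of the energy. In two waves this
first integral is lost, and the resonant velocities are dense in $\R$.
To the best of our knowledge, the existence of exact multiple-wave
solutions near a Maxwellian has remained open, even for standing waves.
Related constructions deal with patches, i.e., with characteristic
functions of moving domains: see~\cite{Rou} for travelling electron
layers and~\cite{BHM} for quasi-periodic vortex patches of the Euler
equation. A patch belongs to $W^{\sigma,p}$ only for $\sigma<1/p$.

Here we prove that exact superpositions exist in the whole range of
regularity found in~\cite{LZ} for one wave. Given wave numbers
$k_1,\ldots,k_d$, nonzero amplitudes $A_1,\ldots,A_d$ and almost any
frequencies $\omega_1,\ldots,\omega_d$, we construct quasi-periodic
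solutions of~\eqref{VP} such that
$$
\mathsf E(t,x)=\eps\sum_{j=1}^d A_j\sin(k_jx-\omega_jt+\vartheta_j)+O(\eps^2)
$$
uniformly in time, with arbitrary phases $\vartheta_j$. The function
$f(t)$ stays as close as we wish to $\feq$ in $W^{\sigma,p}$, for any
$\sigma<1+1/p$. The precise statement is Theorem~\ref{thm:main}. Our
distribution functions are constant on the regions where electrons are
trapped. We make no claim about their stability, nor about their being
the limits of other solutions.

The starting point has an analogue in Celestial Mechanics. Mastroianni
and Locatelli~\cite{ML} study a light exoplanet by prescribing the
quasi-periodic motion of the heavy ones and inserting it in the
equations of the light one. They construct KAM tori for the resulting
{\it restricted} model, after reducing its symmetry and adjusting some
parameters by a Newton-like method so as to reach preselected
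frequencies. Each electron is analogous to their light planet, and the
waves to their heavy ones. The new difficulty is that the electrons
together generate the waves, so a whole Cantor family of tori must be
found along with the field. No computer assistance is used.

Two observations make this possible. First, the small divisors of the
single tori cause no loss of derivatives once they are integrated over
the family, provided that a certain Cauchy transform is bounded at the
resonant velocities (Lemma~\ref{lem:noloss}). This is similar in spirit
to velocity averaging~\cite{GLPS}. Second, an equilibrium can be
flattened around all the resonant velocities in such a way that this
transform is bounded and, at these velocities, the dielectric function
is small only near the prescribed waves (Proposition~\ref{prop:eq}). For
this we use a conformal construction that is classical in the study of
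the analytic capacity of subsets of the line~\cite{Pom}. The remaining
tools are known ones: the description of $f$ through its level
curves~\cite{Bes}, the scaling argument of~\cite{LZ}, the factorization
of the linearized torus equation~\cite{SZ}, and Newton's method with an
approximate inverse~\cite{Zeh}, in which the directions of the phases
are treated separately as in~\cite{BB}.

Section~\ref{sec:model} introduces the restricted model and the
conditions of self-consistency. The equilibrium from which the waves
bifurcate is built in Section~\ref{sec:eq}. In Section~\ref{sec:KAM} we
solve the equations for the tori and the field. Section~\ref{sec:final}
recovers the distribution function and ends with the main theorem.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The quasi-periodic restricted Hamiltonian model of an electron
in the field of $d$ waves}
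\label{sec:model}

We fix $d\ge1$, a vector $k=(k_1,\ldots,k_d)$ of positive integers,
nonzero real numbers $A_1,\ldots,A_d$, and $\omega\in\R^d$. We assume
that, for some $\gamma_*,\tau_*>0$,
\begin{equation}
\label{dioph}
|m\cdot\omega|\ge\gamma_*|m|^{-\tau_*}
\qquad\forall\ m\in\Z^d\setminus\{0\}\ \text{ such that }\ m\cdot k=0\,.
\end{equation}
This holds for almost every $\omega$. It implies that the {\it phase
velocities} $v_j=\omega_j/k_j$ are distinct, and for $d=2$ it is
equivalent to $v_1\ne v_2$. For $n\in\Z^d$ we put $\kappa_n=n\cdot k\in\Z$
and $\nu_n=n\cdot\omega$. If $\kappa_n\ne0$, we call
$u_n=\nu_n/\kappa_n$ a {\it resonant velocity}.

All our functions depend on $(t,x)$ through
$\theta=kx-\omega t+\vartheta\in\T^d$. The derivatives with respect to
$x$, to $t$, and along a motion with velocity $c$ become
$$
D=k\cdot\partial_\theta\,,\qquad T=-\omega\cdot\partial_\theta\,,\qquad
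L=L_c=T+cD\,.
$$
They multiply $\ee^{\ii n\cdot\theta}$ by $\ii\kappa_n$, $-\ii\nu_n$ and
$\ii(c\kappa_n-\nu_n)$, respectively. The operators $D^{-1}$, $T^{-1}$,
$L^{-1}$ divide by these numbers, and are set to zero on the harmonics
for which the divisor vanishes. We write $\partial_j$ for
$\partial/\partial\theta_j$, $\avg g$ for the mean over $\T^d$, and
$$
[g](\theta)=\frac1{2\pi}\int_0^{2\pi}g(\theta+kx)\,dx
$$
for the space average, which keeps the harmonics with $\kappa_n=0$.

Let us preassign the field $\mathsf E=\eps E(\theta)$, with $[E]=0$. The
motion of an electron is then ruled by the Hamiltonian with $1+d/2$
degrees of freedom
\begin{equation}
\label{ham}
H(v,x,\mathsf p,\mathsf q)=-\omega\cdot\mathsf p+\frac{v^2}2
-\eps\,(D^{-1}E)(kx+\mathsf q)\,,
\end{equation}
where $\mathsf p\in\R^d$ are dummy actions conjugate to the angles
$\mathsf q=\vartheta-\omega t$. A torus with mean velocity $c$ is
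described by a function $X=X_c:\T^d\to\R$ with $|\eps DX|<1$, to which
we associate
\begin{equation}
\label{defK}
K(\theta)=\theta+\eps kX(\theta)\,,\qquad \ell=1+\eps DX\,,\qquad
W=(LX)\circ K^{-1}\,,\qquad V=c+\eps W\,.
\end{equation}
The map $K$ is a diffeomorphism of each circle
$\{\theta+kx:\,x\in\T\}$, with derivative $\ell$. Setting
$K_*g=(g/\ell)\circ K^{-1}$, we have
\begin{equation}
\label{ident}
D(g\circ K)=\ell\,(Dg)\circ K\,,\qquad
[g_1\,K_*g_2]=[(g_1\circ K)\,g_2]\,,\qquad
[g_1\,D^{-1}g_2]=-[g_2\,D^{-1}g_1]\,.
\end{equation}
Multiplication by a function $\alpha$ with $D\alpha=0$ commutes with
$D^{\pm1}$, $K_*$, $[\,\cdot\,]$ and the composition with $K$.

\begin{lemma}
\label{lem:graph}
Let $X$ and $E$ be of class $C^2$, with $L^2X=E\circ K$. Then the moving
graph $v=V(kx-\omega t+\vartheta)$ is invariant under the flow
of~\eqref{ham}, and $[W]$ is constant.
\end{lemma}

\begin{proof}
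Applying $L$ to $W\circ K=LX$ gives $TW+(c+\eps W)DW=E$. This means
$\partial_tV+V\partial_xV=\mathsf E$, which is the invariance of the
graph. Its space average is $T[W]=0$, so $[W]$ is constant
by~\eqref{dioph}.
\end{proof}

Suppose that $f$ takes the value $f_\lambda(c)$ on the graph of $V_c$,
where $f_\lambda$ is a compactly supported profile depending on some
parameters $\lambda$, and put $\mu_\lambda=-f_\lambda'$. Tori are needed
only where $\mu_\lambda(c)\ne0$, and an integration by parts gives
$\int f\,dv=\int V_c\,\mu_\lambda\,dc$. We are thus led to solve
$\Fc=(\Fc_1,\Fc_2,\Fc_3)=0$ for the unknown $z=(X,E,\lambda)$, where
\begin{equation}
\label{defF}
\Fc_1=L^2X-E\circ K\,,\quad
\Fc_2=E-D^{-1}\!\int W\mu_\lambda\,dc\,,\quad
\Fc_3=\int\big(c+\eps\avg W\big)\mu_\lambda\,dc-1\,.
\end{equation}
For $\eps=0$ the first equation gives $X=L^{-2}E$. Then $\Fc_2$
multiplies the $n$-th harmonic of $E$ by the dielectric function
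$1+\kappa_n^{-2}G[\mu_\lambda](u_n)$, where
$$
G[\mu](u)=\int_\R\frac{\mu(c)}{c-u}\,dc
$$
denotes the Cauchy transform.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of a homogeneous equilibrium adapted to the
resonances}
\label{sec:eq}

We fix $1<p<\infty$ and $0\le\sigma<1+1/p$, and we choose $\beta$ with
$\max\{0,\sigma-1\}<\beta<1/p$. For functions on $\R$ or on $\T\times\R$
we write
$$
\|f\|_{\sigma,p}=\|f\|_{W^{\sigma,p}}+\|(1+v^2)f\|_{L^1}\,,
$$
the fractional spaces being defined by the Gagliardo seminorm. We also
fix $\feq\ge0$ with $\int\feq\,dv=1$ and $\|\feq\|_{\sigma,p}<\infty$.
For a compactly supported $\mu$ vanishing near $v_1,\ldots,v_d$, let
$$
\Theta(\mu)=\Big(\int c\,\mu\,dc\,,\ k_1^{-2}G[\mu](v_1)\,,\ \ldots\,,\
k_d^{-2}G[\mu](v_d)\Big)\in\R^{d+1}\,.
$$
If $\mu=-f'$ with $f$ compactly supported, the first component is
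$\int f\,dv$.

\subsection{Tuning of the dispersion relation}

The first step follows the scaling argument of~\cite{LZ}.

\begin{lemma}
\label{lem:tune}
For every $\delta>0$ there are $\bar f,\phi_0,\ldots,\phi_d\in
C_c^\infty(\R)$, all constant near each $v_j$, with the following
properties. The function $\bar f$ is nonnegative, it is positive on the
supports of the $\phi_i$, and $\|\bar f-\feq\|_{\sigma,p}<\delta$.
Moreover, $\Theta(-\bar f')=(1,-1,\ldots,-1)$, the derivative of
$G[-\bar f']$ is nonzero at each $v_j$, and
$\Theta(-\phi_0'),\ldots,\Theta(-\phi_d')$ is the canonical basis of
$\R^{d+1}$.
\end{lemma}

\begin{proof}
By approximation we can assume that $\feq\in C_c^\infty$ is positive on
an open interval containing all the $v_j$. Inside it we choose a compact
interval $J_0$ containing none of them. If $\phi$ vanishes near $u$, then
$G[-\phi'](u)=-\int\phi(c)(c-u)^{-2}dc$. The functions $1$,
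$(c-v_j)^{-2}$, $(c-v_j)^{-3}$ are linearly independent on $J_0$. Hence
there is a finite-dimensional space of smooth functions $\phi$ supported
in $J_0$ on which $\Theta(-\phi')$ and the derivatives of $G[-\phi']$ at
the $v_j$ are linear coordinates. We take $\phi_0,\ldots,\phi_d$ in this
space.

If $\chi$ stays bounded in $C^2$ and has its support in a fixed
interval, then
\begin{equation}
\label{scaling}
\big\|\varrho\,\chi\big((\cdot-v_j)/\varrho\big)\big\|_{\sigma,p}
=O(\varrho^{1+1/p-\sigma})\to0\qquad\text{as }\varrho\to0\,.
\end{equation}
We first replace $\feq$ near each $v_j$ by the constant $\feq(v_j)$,
using a cut-off of small width $\varrho$. This preserves positivity, and
the change is of the form~\eqref{scaling}. Next, we take
$\chi\in C_c^\infty(\R\setminus\{0\})$ with $\int\chi(c)c^{-2}dc=-1$ and
add $\sum_jt_j\varrho'\chi((v-v_j)/\varrho')$. The Cauchy transform at
$v_j$ changes by $t_j+O(\varrho'^{\,2}|t|)$. So it can be made equal to
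$-k_j^2$ for all $j$, with $t$ bounded as $\varrho'\to0$. For small
$\varrho'$ this change preserves positivity and is small
by~\eqref{scaling}. Finally, a small correction supported in $J_0$
restores the total mass and makes the derivatives nonzero, without
changing the values at the $v_j$.
\end{proof}

\subsection{Opening of gaps around the resonant velocities}

The derivative of the profile has to vanish around a dense set of
points. Multiplying it by a characteristic function would create
logarithmic singularities of the Cauchy transform. We compose the
transform with a self-map of the upper half-plane instead.

Let $I=[c_-,c_+]$, let $\Oc\subset\R$ be open with $|\Oc|<|I|$, and put
$B=I\setminus\Oc$. The function $G[\ind_I](u)=\log\frac{u-c_+}{u-c_-}$
maps the upper half-plane conformally onto the strip
$0<{\rm Im}\,\zeta<\pi$, with inverse
$$
\Xi(\zeta)=\frac{c_+-c_-\ee^\zeta}{1-\ee^\zeta}\,.
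$$
The map $\Xi$ sends $\R+\ii\pi$ onto the interior of $I$, and $\R$ onto
$(\R\cup\{\infty\})\setminus I$. The function $G[\ind_B]$ also takes its
values in that strip. Therefore $\psi=\Xi\circ G[\ind_B]$ maps the upper
half-plane into itself. Its boundary values are
$\psi=\Xi(\mathsf h+\ii\pi\ind_B)$ almost everywhere, where $\mathsf h$
is the principal value of $G[\ind_B]$. For a real smooth $\mu$ supported
in the interior of $I$ we define
$$
\widetilde\mu=\ind_B\cdot(\mu\circ\psi)\,.
$$
This function is bounded by $\sup|\mu|$, and it is nonnegative if $\mu$
is.

\begin{lemma}
\label{lem:gaps}
We have $G[\widetilde\mu]=G[\mu]\circ\psi$ in the upper half-plane, and
$\int\widetilde\mu\,dc=\frac{|B|}{|I|}\int\mu\,dc$. Moreover,
\begin{equation}
\label{gapbound}
|G[\widetilde\mu](u)|\le\sup_{\R\setminus I}|G[\mu]|
\qquad\forall\ u\in\R\setminus B\,,
\end{equation}
and, with $C$ independent of $\Oc$,
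\begin{equation}
\label{gapsob}
\|\widetilde\mu-\mu\|_{L^p}\le C|\Oc|^{1/p}\,,\qquad
\|\widetilde\mu\|_{W^{\beta,p}}\le C\big(1+\|\ind_\Oc\|_{W^{\beta,p}}\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
The function $G[\mu]$ is continuous on the closed upper half-plane,
including $\infty$, and its imaginary part on $\R$ is $\pi\mu$. As
$u\to\infty$ we have $G[\ind_B](u)\sim-|B|/u$, hence
$\psi(u)\sim u|I|/|B|$. So $G[\mu]\circ\psi$ is bounded and $O(1/u)$. It
belongs to the Hardy space $H^2$, and therefore it is the Cauchy
transform of $\pi^{-1}$ times its imaginary part on $\R$, which is
$\widetilde\mu$. Comparing the terms of order $1/u$ gives the integral.
At a point $u\in\R\setminus B$ the function $G[\ind_B]$ is analytic and
real, so $\psi(u)\in(\R\cup\{\infty\})\setminus I$. This
proves~\eqref{gapbound}.

Write $\widetilde\mu=\ind_B\,\Phi(\mathsf h)$, where
$\Phi(t)=\mu(\Xi(t+\ii\pi))$ is bounded and Lipschitz. The same formula
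with $I$ in place of $B$ gives $\mu$. The Hilbert transform is bounded on
$L^p$, whence the first estimate in~\eqref{gapsob}. It commutes with
translations, so it is also bounded for the Gagliardo seminorm. The
seminorm of $\widetilde\mu$ is thus at most a constant times that of
$\ind_B$. The latter is at most the sum of those of $\ind_I$ and
$\ind_\Oc$, and that of $\ind_I$ is finite because $\beta p<1$.
\end{proof}

\begin{proposition}
\label{prop:eq}
For every $\delta>0$ there are $\gamma,\tau>0$, a compact set
$\Cc\subset\R$, disjoint open intervals $J_j\ni v_j$ $(1\le j\le d)$, and
compactly supported Lipschitz functions
$f_*,f_0,\ldots,f_d\in W^{1+\beta,p}(\R)$ with the following properties.
Put $\mu_*=-f_*'$, $\mu_j=-f_j'$, $G_*=G[\mu_*]$ and, for
$\lambda\in\R^{d+1}$,
$$
f_\lambda=f_*+\sum_{j=0}^d\lambda_jf_j\,,\qquad \mu_\lambda=-f_\lambda'\,.
$$
\begin{itemize}
\item[\rm(a)] $|c\kappa_n-\nu_n|\ge\gamma|n|^{-\tau}$ for all $c\in\Cc$
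and $n\ne0$, and $\mu_*,\mu_0,\ldots,\mu_d$ vanish outside $\Cc$.
\item[\rm(b)] $\|f_*-\feq\|_{\sigma,p}<\delta$, and $f_\lambda\ge0$ for
small $\lambda$.
\item[\rm(c)] $\Theta(\mu_\lambda)=(1,-1,\ldots,-1)+\lambda$.
\item[\rm(d)] $G_*,G[\mu_0],\ldots,G[\mu_d]$ are bounded on the set of the
resonant velocities.
\item[\rm(e)] $|G_*(u_n)|\le1/2$ if $u_n\notin J:=\bigcup_jJ_j$. On $J_j$
the function $G_*$ is real analytic, $|k_j^2+G_*|\le1/2$ and
$\inf|G_*'|>0$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $\bar f$ and $\phi_i$ from Lemma~\ref{lem:tune} with $\delta/2$ in
place of $\delta$. Put $\bar\mu=-\bar f'$ and $\bar\mu_i=-\phi_i'$. Choose
$R$ so large that $(-R,R)$ contains the $v_j$ and the supports of
$\bar f$ and of the $\phi_i$, and that $|G[\bar\mu]|\le1/4$ on
$\R\setminus[-R,R]$. Choose the intervals $J_j$ so small that, on a
neighbourhood of the closure of $J_j$ contained in $(-R,R)$, the functions
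$\bar\mu,\bar\mu_i$ vanish, $|k_j^2+G[\bar\mu]|\le1/4$, and the derivative
of $G[\bar\mu]$ is nonzero. By the Borel--Cantelli lemma we can take
their endpoints at a distance at least $\gamma_0|n|^{-d-1}$ from every
$u_n$, for some $\gamma_0>0$.

Fix $\tau\ge\max\{\tau_*,3d+3\}$ with $\tau(1-\beta p)>d$. For
$0<\gamma\le\min\{\gamma_*,\gamma_0/2\}$ let
$$
\Oc=\bigcup_{n:\ u_n\notin J}
\big(u_n-\gamma|n|^{-\tau},\,u_n+\gamma|n|^{-\tau}\big)\,,\qquad
\Cc=[-R-2,R+2]\setminus(\Oc\cup J)\,.
$$
Every $c\in\Cc$ satisfies $|c-u_n|\ge\gamma|n|^{-\tau}$, whether or not
$u_n\in J$. Together with~\eqref{dioph}, this gives the inequality
in~(a). The $n$-th interval of $\Oc$ is at a distance at least
$\frac12\gamma_0|n|^{-d-1}$ from $J$. Moreover, the $p$-th power of the
Gagliardo seminorm of a characteristic function is subadditive under
unions, and it is $Ct^{1-\beta p}$ for an interval of length $t$. Thus,
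as $\gamma\to0$,
\begin{equation}
\label{Osmall}
|\Oc|=O(\gamma)\,,\qquad
\int_\Oc\frac{dc}{{\rm dist}(c,J)^2}=O(\gamma)\,,\qquad
\|\ind_\Oc\|_{W^{\beta,p}}=O(1)\,.
\end{equation}

We apply Lemma~\ref{lem:gaps} with $I=[-R,R]$ to $\bar\mu$ and to the
$\bar\mu_i$, and we call the results $\widetilde\mu$ and
$\widetilde\mu_i$. They have zero integral. On $J$ the difference
$G[\ind_I]-G[\ind_B]=G[\ind_{I\cap\Oc}]$ is real, and it is $O(\gamma)$ in
$C^1$ by~\eqref{Osmall}. Hence $\psi$ is real analytic on $J$ and tends to
the identity in $C^1(J)$. For small $\gamma$, therefore, $\widetilde\mu$
and the $\widetilde\mu_i$ vanish on $J$, and their Cauchy transforms tend
to those of $\bar\mu$ and $\bar\mu_i$ in $C^1(J)$. In particular, the
vectors $\Theta(\widetilde\mu_i)$ tend to the canonical basis. We define
$\mu_0,\ldots,\mu_d$ as the linear combinations of the $\widetilde\mu_i$
that $\Theta$ maps exactly to this basis. Their matrix of coefficients
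tends to the identity.

To ensure positivity we add a low plateau. Take nonzero smooth functions
$\chi_\pm\ge0$ supported in the interior of $I_\pm=\pm[R+1,R+2]$, apply
Lemma~\ref{lem:gaps} on $I_\pm$ with the same set $\Oc$, and put
$$
\mu_{\rm pl}=\frac{\widetilde\chi_+}{\int\widetilde\chi_+}
-\frac{\widetilde\chi_-}{\int\widetilde\chi_-}\,.
$$
The function $v\mapsto\int_v^\infty\mu_{\rm pl}$ is nonnegative, compactly
supported and equal to $1$ on $[-R,R]$. Uniformly for small $\gamma$,
$G[\mu_{\rm pl}]$ is bounded in $C^1(J)$ and, by~\eqref{gapbound}, at all
the resonant velocities. For $\varsigma>0$ we define
$$
\mu_*=\widetilde\mu+\varsigma\mu_{\rm pl}+\sum_{j=0}^d\lambda_j^*\mu_j\,,
\qquad f_*(v)=\int_v^\infty\mu_*\,dc\,,\qquad
f_j(v)=\int_v^\infty\mu_j\,dc\,,
$$
where $\lambda^*$ is chosen so that (c) holds. Then
$\lambda^*=O(\varsigma)+o(1)$, where $o(1)$ refers to $\gamma\to0$. We take
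first $\varsigma$ small, and then $\gamma$ small.

Properties (a), (c) and (d) follow from the construction
and~\eqref{gapbound}. If $u_n\notin J$, then $u_n\in\Oc$, and
\eqref{gapbound} gives $|G_*(u_n)|\le1/4+O(\varsigma)+o(1)$. In $C^1(J)$ we
have $G_*=G[\bar\mu]+O(\varsigma)+o(1)$. This proves (e).
By~\eqref{gapsob} and~\eqref{Osmall}, $f_*-\bar f$ is small in $W^{1,p}$ and
bounded in $W^{1+\beta,p}$, with support in $[-R-2,R+2]$. By
interpolation it is small for $\|\cdot\|_{\sigma,p}$. Finally, outside
$[-R,R]$ we have $f_\lambda=\varsigma\int_v^\infty\mu_{\rm pl}\ge0$. On
$[-R,R]$ we have, uniformly,
$f_*=\varsigma+\bar f+\sum_j\lambda_j^*\phi_j+o(1)\ge\varsigma/2$, because
$\bar f>0$ on the supports of the $\phi_j$. This proves (b).
\end{proof}

From now on these objects are fixed. We also fix $\nu_*>0$ so small that
$v_j\pm\nu_*/k_j\in J_j$, and that $2\nu_*<|\omega_i-\omega_j|$ whenever
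$i\ne j$ and $k_i=k_j$. We say that $n$ is {\it near a wave} if
$\kappa_n=\pm k_j$ and $|\nu_n\mp\omega_j|\le\nu_*$ for some $j$ and some
sign. In that case $j$ and the sign are unique. The dielectric function
$$
\Delta_n=1+\kappa_n^{-2}G_*(u_n)\qquad(\kappa_n\ne0)
$$
is bounded, and
\begin{equation}
\label{Deltalow}
\inf\big\{|\Delta_n|:\ \kappa_n\ne0\,,\ n\text{ is not near a wave}\big\}>0\,.
\end{equation}
Indeed, if $u_n\notin J$, then $\Delta_n\ge1/2$. If $u_n\in J_j$ and
$|\kappa_n|\ne k_j$, then
$\kappa_n^2|\Delta_n|\ge|\kappa_n^2-k_j^2|-1/2$. If $u_n\in J_j$ and
$|\kappa_n|=k_j$, then $|u_n-v_j|>\nu_*/k_j$, and we use
$G_*(v_j)=-k_j^2$ together with $\inf_{J_j}|G_*'|>0$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of the KAM tori together with the self-consistent
field}
\label{sec:KAM}

\subsection{Functional setting}

For a function on $\T^d$ and an integer $s\ge0$, $\|\cdot\|_s$ is the
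$H^s$ norm. For a {\it family} $g=(g_c)_{c\in\Cc}$ of such functions we put
$$
\|g\|_s=\sup_{c}\|g_c\|_{H^s}+
\sup_{c\ne c'}\frac{\|g_c-g_{c'}\|_{H^s}}{|c-c'|}\,.
$$
The norm of a tuple is the sum of the norms of its entries. In the
unknown $z=(X,E,\lambda)$, $X$ is a family of odd functions of $\theta$,
$E$ is odd with $[E]=0$, and $\lambda\in\R^{d+1}$. Then $\ell$ and $W$ are
even, $\Fc_1$ is a family of odd functions, and $\Fc_2$ is odd with
$[\Fc_2]=0$. By Proposition~\ref{prop:eq}(c), for $\eps=0$ the equation
$\Fc=0$ has the solution
$$
z^0=(X^0,E^0,0)\,,\qquad E^0=\sum_{j=1}^dA_j\sin\theta_j\,,\qquad
X^0=L^{-2}E^0\,.
$$
A superscript $0$ will always mean evaluation at $\eps=0$, $z=z^0$. We take
$\eps\ge0$, we put
$$
\eta_s=\eps+\|z-z^0\|_s\,,
$$
and we consider smooth $z$ with $\eta_a$ small. Here $a$ denotes an integer
depending only on $d$ and $\tau$, which may be increased finitely many
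times. The constants $C$ may depend on $s$ and on the objects already
fixed, but not on $\eps$ and $z$.

We use the standard estimates for products and compositions (see, e.g.,
\cite{Ham} and the appendix of~\cite{Bal}), valid when
$\|\eps X\|_{C^2}$ is small:
\begin{equation}
\label{moser}
\begin{aligned}
\|\phi g\|_{H^s}&\le
C\big(\|\phi\|_{C^0}\|g\|_{H^s}+\|\phi\|_{C^s}\|g\|_{L^2}\big)\,,\\
\|g\circ K^{\pm1}\|_{H^s}+\|K_*g\|_{H^s}&\le
C\big(\|g\|_{H^s}+\|\eps X\|_{C^{s+2}}\|g\|_{L^2}\big)\,.
\end{aligned}
\end{equation}
By~\eqref{dioph} and Proposition~\ref{prop:eq}(a), the operators $T^{-1}$,
$L^{-1}$ and
$$
M=L^{-1}D
$$
lose a finite number of derivatives on families. The operator $M$
multiplies the $n$-th harmonic by $1/(c-u_n)$ if $\kappa_n\ne0$, and by $0$
otherwise. We call a linear operator $h\mapsto\mathcal Th$, depending on
$(\eps,z)$, {\it tame} if
$$
\|\mathcal Th\|_s\le C\big(\|h\|_{s+a}+\eta_{s+a}\|h\|_a\big)\,.
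$$
All the operations just listed are tame, differences in $c$ being
estimated by the mean value formula, and so are their compositions. The
same estimates and Taylor's formula give
\begin{equation}
\label{Fest}
\begin{gathered}
\|\Fc(z)\|_s\le C\eta_{s+a}\,,\qquad
\|\Fc'(z)\hat z\|_0\le C\|\hat z\|_a\,,\\
\|\Fc(z+\hat z)-\Fc(z)-\Fc'(z)\hat z\|_0\le C\|\hat z\|_a^2\,,
\end{gathered}
\end{equation}
the last one for small $\|\hat z\|_a$.

\subsection{Integration of the small divisors over the family of tori}

The following estimates are the core of the proof. Although they involve
$M$, they lose no derivative on $g$.

\begin{lemma}
\label{lem:noloss}
Let $\mu$ be one of $\mu_*,\mu_0,\ldots,\mu_d$. For smooth families $g$ and
$\phi$,
\begin{align}
\Big\|\int\phi\,(Mg)\,\mu\,dc\Big\|_s
&\le C\big(\|\phi\|_a\|g\|_s+\|\phi\|_{s+a}\|g\|_0\big)\,,
\label{noloss1}\\
\Big\|D^{-1}\!\int\big((K_*-1)Mg\big)\,\mu\,dc\Big\|_s
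&\le C\eps\big(\|g\|_s+\|X\|_{s+a}\|g\|_0\big)\,.
\label{noloss2}
\end{align}
\end{lemma}

\begin{proof}
Fix a bounded open interval $I\supset\Cc$. We extend $g$, $\phi$ and $X$
continuously to $c\in\R$, by zero outside $I$ and affinely on each
component of $I\setminus\Cc$. This multiplies their norms at most by a fixed
constant. Put
$$
\Gamma(c)=\int_{-\infty}^c(Mg)_{c'}\,\mu(c')\,dc'\,.
$$
We claim that
\begin{equation}
\label{Gamma}
\int_I\|\Gamma(c)\|_{H^s}^2\,dc\le C\|g\|_s^2\,.
\end{equation}
Let $g_n(c)$ and $\Gamma_n(c)$ be the Fourier coefficients, and let
$\mathsf g_n=\|\partial_cg_n\|_{L^2(\R)}$. If $\kappa_n=0$, then
$\Gamma_n=0$. Otherwise,
$$
\Gamma_n(c)=\int_{-\infty}^c\frac{g_n(c')-g_n(u_n)}{c'-u_n}\,\mu(c')\,dc'
+g_n(u_n)\int_{-\infty}^c\frac{\mu(c')}{c'-u_n}\,dc'\,.
$$
Since $|g_n(c')-g_n(u_n)|\le\mathsf g_n|c'-u_n|^{1/2}$ and $\mu$ is bounded
with compact support, the first term is at most $C\mathsf g_n$. The second
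term vanishes unless $u_n\in I$, and $|g_n(u_n)|\le C\mathsf g_n$. For
$c,u_n\in I$, the last integral is at most $C(1+|\log|c-u_n||)$ in modulus.
This is clear if $c<u_n$. If $c>u_n$, we write the integral as
$G[\mu](u_n)$ minus the integral over $(c,\infty)$, and we use
Proposition~\ref{prop:eq}(d). Thus
$\int_I|\Gamma_n|^2dc\le C\mathsf g_n^2$ uniformly in $n$. Multiplying by
$(1+|n|^2)^s$ and summing, we bound the left-hand side of~\eqref{Gamma} by
$C\int_I\|\partial_cg\|_{H^s}^2dc$, which proves the claim.

Now we integrate by parts in $c$. At the endpoints of $I$ we have $\phi=0$
and $K={\rm id}$, so there are no boundary terms:
$$
\int\phi\,(Mg)\,\mu\,dc=-\int_I(\partial_c\phi)\,\Gamma\,dc\,,\qquad
\int\big((K_*-1)Mg\big)\,\mu\,dc=
\eps D\int_IK_*\big((\partial_cX)\,\Gamma\big)\,dc\,.
$$
To check the second formula, pair it with a smooth function $\chi(\theta)$
and use $\partial_c(\chi\circ K)=\eps(\partial_cX)\,(D\chi)\circ K$. Both
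estimates now follow from~\eqref{moser}, \eqref{Gamma} and the Sobolev
embedding.
\end{proof}

\subsection{Reduction of the phases of the waves}

Let $\hat z=(\hat X,\hat E,\hat\lambda)$ be a variation of $z$, and put
$w=\ell^2L(\hat X/\ell)=\ell L\hat X-\hat XL\ell$. We have
$\Fc_1'\hat z=L^2\hat X-\eps\hat X\,(DE)\circ K-\hat E\circ K$ and
$\eps D\Fc_1=L^2\ell-\eps\ell\,(DE)\circ K$. Moreover, $W\circ K=LX$ gives
$\eps(DW)\circ K=(L\ell)/\ell$, so the variation of $W$ is $K_*w$. Therefore
\begin{equation}
\label{lin}
\begin{aligned}
\ell\,\Fc_1'\hat z&=Lw-\ell\,\hat E\circ K+\eps\hat X\,D\Fc_1\,,\\
\Fc_2'\hat z&=\hat E-D^{-1}\!\int(K_*w)\,\mu_\lambda\,dc
+\sum_{j=0}^d\hat\lambda_jY_j\,,\qquad
Y_j=-D^{-1}\!\int W\mu_j\,dc\,,\\
\Fc_3'\hat z&=\eps\int\avg w\,\mu_\lambda\,dc
+\sum_{j=0}^d\hat\lambda_j\int\big(c+\eps\avg W\big)\mu_j\,dc\,.
\end{aligned}
\end{equation}
These formulas do not depend on the parity of $\hat z$.

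When $d\ge3$ there is a second source of small divisors, because $\Delta_n$
takes arbitrarily small nonzero values near the waves. They come from the
invariance of the problem under translations of $\theta$, and we use this
invariance to remove them. For $1\le i,j\le d$ we define
$$
\begin{gathered}
S_j=L^{-1}\big((D^{-1}\partial_jE)\circ K\big)\,,\qquad
\Omega_{ij}=\int[S_i\,DS_j]\,\mu_\lambda\,dc\,,\\
\Rc_j=\partial_jE-D^{-1}\!\int(K_*DS_j)\,\mu_\lambda\,dc\,.
\end{gathered}
$$
The function $(D^{-1}\partial_jE)\circ K$ is odd, so it has zero mean. Hence
$S_j$ is even, and
\begin{equation}
\label{LS}
LS_j=(D^{-1}\partial_jE)\circ K\,,\qquad
LDS_j=\ell\,(\partial_jE)\circ K\,.
\end{equation}

\begin{lemma}
\label{lem:noether}
For every family $q$ and every function $e$ with $[e]=0$,
\begin{equation}
\label{noether}
\begin{aligned}
T\!\int[S_i\,q]\,\mu_\lambda\,dc={}&
\Big[\partial_iE\,\Big(e-D^{-1}\!\int(K_*q)\,\mu_\lambda\,dc\Big)\Big]
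-[\Rc_i\,e]\\
&+\int\big[S_i\,(Lq-\ell\,e\circ K)\big]\,\mu_\lambda\,dc\,.
\end{aligned}
\end{equation}
Moreover, $\|\Rc_j\|_{C^0}+\|\Omega_{ij}\|_{C^0}\le C\|\Fc(z)\|_a$.
\end{lemma}

\begin{proof}
We have $T[S_iq]=[L(S_iq)]=[q\,LS_i]+[S_i\,Lq]$. By~\eqref{ident}
and~\eqref{LS},
$$
\begin{gathered}
{}[q\,LS_i]=-[\partial_iE\;D^{-1}K_*q]\,,\\
{}[S_i\,\ell\,e\circ K]=-\big[DS_i\;(D^{-1}e)\circ K\big]
=[e\;D^{-1}K_*DS_i]\,.
\end{gathered}
$$
Integrating against $\mu_\lambda$ gives~\eqref{noether}.

The maps $\Fc_1$ and $\Fc_2$ commute with translations of $\theta$. So their
derivatives in the direction $(\partial_jX,\partial_jE,0)$ are
$\partial_j\Fc_1$ and $\partial_j\Fc_2$. The corresponding function
$w_j=\ell^2L(\partial_jX/\ell)$ is odd, and so is $DS_j$. From~\eqref{lin}
and~\eqref{LS} we get
$$
\begin{gathered}
w_j-DS_j=L^{-1}\big(\ell\,\partial_j\Fc_1-\eps\,\partial_jX\,D\Fc_1\big)\,,\\
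\Rc_j=\partial_j\Fc_2+D^{-1}\!\int K_*(w_j-DS_j)\,\mu_\lambda\,dc\,.
\end{gathered}
$$
Thus $\Rc_j$ is the image of $\Fc(z)$ under a tame operator. Next,
\eqref{noether} with $q=DS_j$ and $e=\partial_jE$ gives
$T\Omega_{ij}=[\Rc_j\,\partial_iE]-[\Rc_i\,\partial_jE]$. The function
$\Omega_{ij}$ is odd and $D\Omega_{ij}=0$, so
$\Omega_{ij}=T^{-1}T\Omega_{ij}$ by~\eqref{dioph}. Hence it is also the image
of $\Fc(z)$ under a tame operator.
\end{proof}

\subsection{Approximate solution of the linearized equations}

\begin{proposition}
\label{prop:inv}
There is an integer $a$ with the following property. For every $\bar s$
there is $\eta_*>0$ such that, if $z$ is smooth and $\eta_a\le\eta_*$, then
there is a linear operator $\Ic(z)$ satisfying
\begin{align}
\|\Ic(z)h\|_s&\le C\big(\|h\|_{s+a}+\eta_{s+a}\|h\|_a\big)
\qquad(0\le s\le\bar s)\,,\label{inv1}\\
\|\Fc'(z)\Ic(z)h-h\|_0&\le C\|\Fc(z)\|_a\|h\|_a\,.\label{inv2}
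\end{align}
Here $h=(h_1,h_2,h_3)$, where $h_1$ is a smooth family of odd functions,
$h_2$ is smooth and odd with $[h_2]=0$, and $h_3\in\R$.
\end{proposition}

The proof takes four steps. Let $P$ be the projection on the harmonics $m$
with $\kappa_m=0$ and $0<|\nu_m|\le\nu_*$. By the choice of $\nu_*$, if
$\alpha=P\alpha$, then
$P[\alpha\cos\theta_i\cos\theta_j]=\frac12\delta_{ij}\alpha$. Hence
$$
Qe=e-2\sum_{j=1}^d\cos\theta_j\;P[e\cos\theta_j]
$$
is a projection, bounded on every $H^s$, whose kernel consists of the sums
$\sum_j\alpha_j\cos\theta_j$ with $\alpha_j=P\alpha_j$.

\subsubsection*{First step: the reduced system}

We introduce the new unknown $y=(e,b_1,\ldots,b_d,\hat\lambda)$, where
$\hat\lambda\in\R^{d+1}$ and
$$
e\text{ is odd}\,,\quad[e]=0\,,\quad Qe=e\,,\quad\avg{e\sin\theta_j}=0\,;
\qquad b_j\text{ is even}\,,\quad Pb_j=b_j\,.
$$
Given $y$ and $h$, we define
\begin{equation}
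\label{ansatz}
\begin{gathered}
\alpha_j=T^{-1}b_j\,,\qquad
g=(D^{-1}e)\circ K-\sum_{j=1}^db_jS_j\,,\qquad
q=Mg+L^{-1}(\ell h_1)+q_0\,,\\
w=q+\sum_{j=1}^d\alpha_jDS_j\,,\qquad
\hat X=\ell\,L^{-1}(\ell^{-2}w)\,,\qquad
\hat E=e+\sum_{j=1}^d\alpha_j\,\partial_jE\,,
\end{gathered}
\end{equation}
where the number $q_0=q_0(c)$ is fixed by the condition
$\avg{\ell^{-2}w}=0$. Thus $\alpha_j$ is a slow modulation of the phase of
the $j$-th wave, and $b_j$ is its time derivative. The functions $g,q,w$ are
even, and $\alpha_j,\hat X,\hat E$ are odd. Furthermore, $[\hat E]=0$,
$w=\ell^2L(\hat X/\ell)$ and $\avg w=q_0$. Since $\ell h_1$ is odd,
\eqref{ident} and~\eqref{LS} give
\begin{equation}
\label{Lq}
Lq=\ell\,e\circ K-\sum_jb_jDS_j+\ell h_1\,,\qquad
Lw=\ell\,\hat E\circ K+\ell h_1\,.
\end{equation}
By~\eqref{lin}, the variation $\hat z=(\hat X,\hat E,\hat\lambda)$ satisfies
\begin{equation}
\label{resid}
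\Fc_1'\hat z-h_1=\eps\,\ell^{-1}\hat X\,D\Fc_1\,,\qquad
\Fc_2'\hat z-h_2=r+\sum_j\alpha_j\Rc_j\,,
\end{equation}
where
$$
r=e-D^{-1}\!\int(K_*q)\,\mu_\lambda\,dc+\sum_{j=0}^d\hat\lambda_jY_j-h_2\,.
$$
For $1\le i\le d$ we also define the even function
$$
Z_i=\int[S_i\,q]\,\mu_\lambda\,dc+T^{-1}\Big\{
\Big[\partial_iE\,\Big(\sum_{j=0}^d\hat\lambda_jY_j-h_2\Big)\Big]
-\int[S_i\,\ell h_1]\,\mu_\lambda\,dc\Big\}\,.
$$
The expression in braces is odd. So~\eqref{noether} and~\eqref{Lq} give
\begin{equation}
\label{TZ}
TZ_i=[r\,\partial_iE]-[\Rc_i\,e]-\sum_jb_j\Omega_{ij}\,.
\end{equation}
The {\it reduced system} is
\begin{equation}
\label{reduced}
Qr=0\,,\qquad PZ_i=0\quad(1\le i\le d)\,,\qquad\Fc_3'\hat z=h_3\,.
\end{equation}
It has the form $\Ac y=\mathcal Th$. Here $\mathcal T$ is tame, and $\Ac y$
is the value of $(Qr,PZ_1,\ldots,PZ_d,\Fc_3'\hat z)$ for $h=0$. The target
space of $\Ac$ consists of an odd function with zero space average that is
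fixed by $Q$, of $d$ even functions fixed by $P$, and of a real number.

\subsubsection*{Second step: inversion at zero amplitude}

We show that $\Ac^0$ is an isomorphism for every norm $\|\cdot\|_s$. Let
$\eps=0$, $z=z^0$ and $h=0$. Then $\Rc_j=\Omega_{ij}=0$ and
$w=L^{-1}\hat E$. By Proposition~\ref{prop:eq}(c) we have $Y_0=0$,
$Y_j=A_j\sin\theta_j$ for $j\ge1$, and $\Fc_3'\hat z=\hat\lambda_0$. Denoting
by $\Delta$ the Fourier multiplier $\Delta_n$, we get from~\eqref{lin},
\eqref{resid} and~\eqref{TZ}
$$
r=\Delta\hat E+\sum_{j=1}^d\hat\lambda_jA_j\sin\theta_j\,,\qquad
PZ_i=A_i\,T^{-1}P[r\cos\theta_i]\,.
$$
We decompose $e=e^\perp+\sum_j\xi_j\sin\theta_j$, where $e^\perp$ has no
harmonic near a wave and $\xi_j=P\xi_j$ is even. Then
$$
\hat E=e^\perp+\sum_j\big(\xi_j\sin\theta_j+A_j\alpha_j\cos\theta_j\big)\,,
\qquad
Qr=\Delta e^\perp+\sum_j\big(\xi_j'+A_j\hat\lambda_j\big)\sin\theta_j\,,
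$$
for some even functions $\xi_j'=P\xi_j'$. The map
$e^\perp\mapsto\Delta e^\perp$ is an isomorphism by~\eqref{Deltalow}, and so
is $\hat\lambda\mapsto(\hat\lambda_0,A_1\hat\lambda_1,\ldots,
A_d\hat\lambda_d)$.

It remains to consider $(\xi_j,b_j)\mapsto(\xi_j',PZ_j)$. Let $m$ be a
harmonic kept by $P$, and put
$$
\nu=\nu_m\,,\qquad\Delta_\pm=1+k_j^{-2}G_*(v_j\pm\nu/k_j)\,,\qquad
\Delta_{\rm e}=\frac{\Delta_++\Delta_-}2\,,\qquad
\Delta_{\rm o}=\frac{\Delta_+-\Delta_-}2\,.
$$
On this harmonic $T^{-1}$ acts as $\ii/\nu$, and
$$
\begin{aligned}
\Delta\big(\ee^{\ii m\cdot\theta}\sin\theta_j\big)&=\ee^{\ii m\cdot\theta}
\big(\Delta_{\rm e}\sin\theta_j-\ii\Delta_{\rm o}\cos\theta_j\big)\,,\\
\Delta\big(\ee^{\ii m\cdot\theta}\cos\theta_j\big)&=\ee^{\ii m\cdot\theta}
\big(\Delta_{\rm e}\cos\theta_j+\ii\Delta_{\rm o}\sin\theta_j\big)\,.
\end{aligned}
$$
Therefore the map acts on the $m$-th Fourier coefficients by the matrix
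$$
\begin{pmatrix}
\Delta_{\rm e}&-A_j\Delta_{\rm o}/\nu\\[1mm]
A_j\Delta_{\rm o}/(2\nu)&-A_j^2\Delta_{\rm e}/(2\nu^2)
\end{pmatrix},
\qquad\text{whose determinant is}\quad
-\frac{A_j^2\,\Delta_+\Delta_-}{2\nu^2}\,.
$$
Since $G_*$ is analytic on $J_j$ and $G_*(v_j)=-k_j^2$, we have
$\Delta_{\rm o}=O(\nu)$ and $\Delta_{\rm e}=O(\nu^2)$, so the entries are
bounded. By Proposition~\ref{prop:eq}(e) we have
$|\Delta_\pm|\ge C^{-1}|\nu|$, so the determinant is bounded away from zero.
Both bounds are uniform in $m$, which completes this step.

\subsubsection*{Third step: inversion at small amplitude}

Call a linear function of $y$ {\it small} if its norm $\|\cdot\|_s$ is at
most
$$
C\big(\eta_a\|y\|_s+\eta_{s+a}\|y\|_0\big)
$$
for every $s$. We claim that $(\Ac-\Ac^0)y$ is small. It is enough to prove
this for smooth $y$, and then to extend $\Ac$ by continuity. Let $h=0$.

The quantities $\ell,E,S_j,Y_j$ differ from their values at $(0,z^0)$ by at
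most $C\eta_{s+a}$ in $\|\cdot\|_s$. In particular, the terms of
$(\Ac-\Ac^0)y$ that contain $\hat\lambda$ are small. Next, since $M$ is
symmetric and $T^{-1}$ is antisymmetric,
$$
\avg{\ell^{-2}}\,q_0=-\big\langle g\,M\ell^{-2}\big\rangle
+\sum_j\big\langle b_j\,T^{-1}[\ell^{-2}DS_j]\big\rangle\,.
$$
Both $M\ell^{-2}$ and $[\ell^{-2}DS_j]$ vanish when $\ell=1$. Hence
$|q_0|\le C\eps\|y\|_0$, and the terms that contain $q_0$ are small.

The only terms left are
\begin{equation}
\label{mainterms}
D^{-1}\!\int(K_*Mg)\,\mu_\lambda\,dc\qquad\text{and}\qquad
\int[S_i\,Mg]\,\mu_\lambda\,dc\,.
\end{equation}
For $c,c'\in\Cc$ we have
$$
(D^{-1}e)\circ K_c-(D^{-1}e)\circ K_{c'}
=\eps\,(X_c-X_{c'})\int_0^1e\circ\big(tK_c+(1-t)K_{c'}\big)\,dt\,,
$$
and the same formula holds with $X_{c'}$ and $K_{c'}$ replaced by $0$ and the
identity. No derivative of $e$ appears on the right. By~\eqref{moser}, the
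family $g-g^0$ is therefore small, Lipschitz part of the norm included. Here
$g^0=D^{-1}e-\sum_jb_jS_j^0$, and $\|g^0\|_s\le C\|y\|_s$. We now make four
successive replacements in~\eqref{mainterms}: $K_*$ by the identity, $S_i$ by
$S_i^0$, $g$ by $g^0$, and $\mu_\lambda$ by $\mu_*$. The first one makes a
small error by~\eqref{noloss2}, and the others do so by~\eqref{noloss1}. This
proves the claim.

Let $\Bc=(\Ac^0)^{-1}(\Ac-\Ac^0)$. Given any finite range of $s$, for
$\eta_a$ small enough we have
$$
\|\Bc y\|_0\le\tfrac12\|y\|_0\,,\qquad
\|\Bc y\|_s\le\tfrac12\|y\|_s+C\eta_{s+a}\|y\|_0\,.
$$
By induction,
$\|\Bc^iy\|_s\le2^{-i}\big(\|y\|_s+2iC\eta_{s+a}\|y\|_0\big)$. So the Neumann
series converges, and $\Ac^{-1}$ is tame in that range of $s$. We solve the
reduced system by $y=\Ac^{-1}\mathcal Th$, and we define $\Ic(z)h$ as the
variation $\hat z$ given by~\eqref{ansatz}. This is a composition of tame
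operators, which proves~\eqref{inv1}. Only $\eta_*$ and $C$, and not $a$,
depend on $\bar s$.

\subsubsection*{Fourth step: estimate of the error}

Since $Qr=0$, we have $r=\sum_jr_j\cos\theta_j$ with $r_j=Pr_j$. Then
$$
P[r\,\partial_iE]=\tfrac12A_ir_i+P\big[r\,\partial_i(E-E^0)\big]\,,
$$
so that $\|r\|_0\le C\sum_i\|P[r\,\partial_iE]\|_0$ for small $\eta_a$. On the
other hand, $PZ_i=0$ and~\eqref{TZ} give
$$
P[r\,\partial_iE]=P\Big([\Rc_i\,e]+\sum_jb_j\Omega_{ij}\Big)\,.
$$
By Lemma~\ref{lem:noether} we conclude that
$\|r\|_0\le C\|\Fc(z)\|_a\|h\|_a$. The other terms in~\eqref{resid} obey the
same bound, and $\Fc_3'\hat z=h_3$ exactly. This proves~\eqref{inv2} and
Proposition~\ref{prop:inv}.\qed

\subsection{Convergence of the Newton-like method}

\begin{proposition}
\label{prop:newton}
For every integer $s_1$ and every sufficiently small $\eps>0$ there is $z$
such that $\Fc(z)=0$ and $\|z-z^0\|_{s_1}\le C\eps$.
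\end{proposition}

\begin{proof}
This is the usual Nash--Moser scheme, which we include because
\eqref{inv1} is available only in a finite range. Fix $a\ge1$ such that
\eqref{Fest} and Proposition~\ref{prop:inv} hold. We can assume
$s_1\ge15a$, and we take $\bar s=4s_1$. Let $\pi_N$ keep the harmonics with
$|n|\le N$ and leave $\lambda$ unchanged. Put
$$
z_0=z^0\,,\qquad\hat z_i=\Ic(z_i)\Fc(z_i)\,,\qquad
z_{i+1}=z_i-\pi_{N_i}\hat z_i\,,\qquad N_{i+1}=N_i^{3/2}\,.
$$
Below, $C$ does not depend on $i$ and $N_0$. Let
$\eps'=C_0N_0^{2s_1}\eps$, where $C_0\ge1$ is such that
$\|\Fc(z^0)\|_0\le C_0\eps$. We take $N_0$ large, and then $\eps$ so small
that $\eps'$ is small. We prove by induction that $z_i$ stays in the domain
of Proposition~\ref{prop:inv} and that
\begin{equation}
\label{induction}
\|\Fc(z_i)\|_0\le\eps'N_i^{-2s_1}\,,\qquad
\eps+\|z_i-z^0\|_{4s_1}\le\eps'N_i^{5a}\,.
\end{equation}
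This is true for $i=0$. Assume it up to the index $i$. By~\eqref{Fest},
$\|\Fc(z_i)\|_{4s_1-a}\le C\eps'N_i^{5a}$. By interpolation,
$\|\Fc(z_i)\|_s\le C\eps'N_i^{s-2s_1}$ for $s\le4s_1-a$. Then~\eqref{inv1}
gives
$$
\|\hat z_i\|_{4s_1-2a}\le C\eps'N_i^{5a}\,,\qquad
\|\hat z_i\|_s\le C\eps'N_i^{s+6a-2s_1}\quad(s\le s_1)\,.
$$
The sum of the norms $\|\hat z_0\|_{s_1},\ldots,\|\hat z_i\|_{s_1}$ is thus
at most $C\eps'$, so $z_{i+1}$ is in the domain. Moreover,
$$
\eps+\|z_{i+1}-z^0\|_{4s_1}\le C\eps'N_i^{7a}\le\eps'N_{i+1}^{5a}\,.
$$
Finally, by~\eqref{Fest} and~\eqref{inv2},
$$
\begin{aligned}
\|\Fc(z_{i+1})\|_0&\le C\big(\|\Fc(z_i)\|_a^2+\|\hat z_i\|_a^2
+\|(1-\pi_{N_i})\hat z_i\|_a\big)\\
&\le C\eps'N_i^{14a-4s_1}\le\eps'N_i^{-3s_1}=\eps'N_{i+1}^{-2s_1}\,.
\end{aligned}
$$
This closes the induction. The sequence $z_i$ converges for
$\|\cdot\|_{s_1}$, and its limit has the required properties.
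\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Quasi-periodic multiple-wave solutions of the Vlasov--Poisson
system}
\label{sec:final}

Let $z=(X,E,\lambda)$ be given by Proposition~\ref{prop:newton}, with $s_1$
large.

\subsection{Regularity of the tori with respect to the mean velocity}

To reach Sobolev exponents larger than $1$ we need more than Lipschitz
dependence on $c$.

\begin{lemma}
\label{lem:whitney}
The map $c\mapsto X_c$ has an extension in $C^{1,1}(\R;C^3(\T^d))$ whose
norm and support are bounded independently of $\eps$.
\end{lemma}

\begin{proof}
Let $c,c'\in\Cc$ and $U=X_{c'}-X_c$, so that
$\|U\|_{H^{s_1}}\le C|c'-c|$. We subtract the equations $\Fc_1=0$ at $c'$ and
at $c$, and we use $L_{c'}=L_c+(c'-c)D$. This gives
$$
\Lambda_cU:=L_c^2U-\eps\,U\,(DE)\circ K_c
=-2(c'-c)\,DL_cX_c+O(|c'-c|^2)
$$
in $H^{s_1-a}$. By~\eqref{lin}, $\ell\Lambda_cU=Lw$ with
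$w=\ell^2L(U/\ell)$. Hence $w$ is equal to $L^{-1}(\ell\Lambda_cU)$ plus the
constant determined by $\avg{\ell^{-2}w}=0$, and $U=\ell L^{-1}(\ell^{-2}w)$
because $U$ is odd. These formulas define a left inverse of $\Lambda_c$ on odd
functions, which loses a fixed number of derivatives and is bounded uniformly
in $c$ and $\eps$. Applying it, we obtain
$$
X_{c'}=X_c+(c'-c)X_c'+O(|c'-c|^2)\qquad\text{in }C^3(\T^d)\,,
$$
where $X_c'$ is bounded and does not depend on $c'$. Exchanging $c$ and $c'$
shows that $X_{c'}'-X_c'=O(|c'-c|)$. These are Whitney's conditions for the
class $C^{1,1}$. The extension is given by cubic Hermite interpolation in the
gaps of $\Cc$, with zero data at two points on either side of $\Cc$ and the
value zero beyond them.
\end{proof}

\subsection{Reconstruction of the distribution function}

We can now collect the previous results in the main statement.

\begin{theorem}
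\label{thm:main}
Let $1<p<\infty$ and $0\le\sigma<1+1/p$. Let $\feq\in W^{\sigma,p}(\R)$ be
nonnegative, with $\int\feq\,dv=1$ and $\int v^2\feq\,dv<\infty$. Let
$k_1,\ldots,k_d$ be positive integers, let $A_1,\ldots,A_d$ be nonzero real
numbers, and let $\omega\in\R^d$ satisfy~\eqref{dioph}.

For every $\delta>0$ and every integer $N\ge2$ there are $\eps_0,C>0$ with
the following property. For each $\eps\in(0,\eps_0]$ there are a function
$E\in C^N(\T^d)$ and a nonnegative, compactly supported Lipschitz function $F$
on $\T^d\times\R$ such that, for every $\vartheta\in\T^d$,
$$
f(t,x,v)=F(kx-\omega t+\vartheta,v)\,,\qquad
\mathsf E(t,x)=\eps E(kx-\omega t+\vartheta)
$$
is a solution\footnote{The function $f$ is constant along all the
characteristics, so the Vlasov equation holds almost everywhere and in the
sense of distributions. The Poisson equation holds everywhere.}
of~\eqref{VP} for all $t\in\R$, and
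$$
\Big\|E-\sum_{j=1}^dA_j\sin\theta_j\Big\|_{C^N}\le C\eps\,,\qquad
\sup_{t\in\R}\|f(t)-\feq\|_{\sigma,p}<\delta\,.
$$
\end{theorem}

\begin{proof}
We apply Proposition~\ref{prop:eq} so that $\|f_*-\feq\|_{\sigma,p}<\delta/2$
for the norm on $\T\times\R$. Then we apply Proposition~\ref{prop:newton} with
$s_1\ge N+d$ large enough for Lemma~\ref{lem:whitney}. This gives the estimate
for $E$, as well as $\lambda=O(\eps)$, so that $f_\lambda\ge0$.

With the extension of Lemma~\ref{lem:whitney}, formula~\eqref{defK} defines
$V_c$ for all $c\in\R$. The map
$$
(\theta,c)\mapsto\big(K_c(\theta)\,,\ c+\eps L_cX_c(\theta)\big)
$$
is $O(\eps)$-close to the identity in $C^{1,1}(\T^d\times\R)$, and it is the
identity for $|c|$ large. Hence it is a diffeomorphism. Let
$\mathsf c(\theta,v)$ be the last component of its inverse. Then
$\mathsf c-v=O(\eps)$ in $C^{1,1}$, and $\mathsf c(\theta,\cdot)$ is the
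inverse of the increasing function $c\mapsto V_c(\theta)$. We define
$$
F(\theta,v)=f_\lambda\big(\mathsf c(\theta,v)\big)
=\int_\Cc\ind_{\{v<V_c(\theta)\}}\,\mu_\lambda(c)\,dc\,.
$$
This function is nonnegative, Lipschitz and compactly supported.

By Lemma~\ref{lem:graph}, for each $c\in\Cc$ the region below the graph of
$V_c$ is invariant under the characteristic flow. So $f$ is constant along the
characteristics. By the same lemma, $[W_c]=\avg{W_c}$ for $c\in\Cc$. The
equations $\Fc_2=0$ and $\Fc_3=0$ then give
$$
\int F\,dv=\int f_\lambda(c)\,\partial_cV_c\,dc
=\int\big(c+\eps\avg W\big)\mu_\lambda\,dc
+\eps\int\big(W-[W]\big)\mu_\lambda\,dc=1+\eps DE\,.
$$
This is the Poisson equation, and $\mathsf E$ has zero mean because $[E]=0$.

Finally, $\nabla f=(f_\lambda'\circ\mathsf c)\nabla\mathsf c$. The space
$W^{\beta,p}$ is preserved by bi-Lipschitz changes of variables and by
multiplication by bounded Lipschitz functions. Hence $f(t)$ is bounded in
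$W^{1+\beta,p}(\T\times\R)$, uniformly in $t$, $\vartheta$ and $\eps$. On the
other hand, $f(t)-f_*$ is $O(\eps)$ in $L^\infty$, with support in a fixed
compact set. Since $\sigma<1+\beta$, interpolation gives
$\sup_t\|f(t)-f_*\|_{\sigma,p}<\delta/2$ for small $\eps$.
\end{proof}

For $d\ge2$ these solutions are not travelling waves, because the field
contains harmonics with different phase velocities. The choice $k=(1,1)$,
$\omega=(\omega_1,-\omega_1)$, $A_1=A_2=1/2$ is allowed for every
$\omega_1\ne0$. With $\vartheta=0$ it gives a solution of period
$2\pi/|\omega_1|$ in time, whose field is the standing wave
$$
\mathsf E=\eps\sin x\,\cos\omega_1t+O(\eps^2)\,.
$$
Multiplying $f$ by a probability density in the transverse velocities gives
quasi-periodic solutions in every space dimension. Lastly, when $\feq$ is a
Maxwellian and $p=2$, the rigidity theorem of~\cite{LZ} recalled in the
Introduction shows that Theorem~\ref{thm:main} is false for every
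$\sigma>3/2$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{Bal} P.~Baldi. Periodic solutions of fully nonlinear autonomous
equations of Benjamin--Ono type. {\it Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire}, 30:33--77, 2013.

\bibitem{Bed} J.~Bedrossian. Nonlinear echoes and Landau damping with
insufficient regularity. {\it Tunisian J. Math.}, 3:121--205, 2021.

\bibitem{BGK} I.~B. Bernstein, J.~M. Greene, and M.~D. Kruskal. Exact
nonlinear plasma oscillations. {\it Phys. Rev.}, 108:546--550, 1957.

\bibitem{BB} M.~Berti and P.~Bolle. A Nash--Moser approach to KAM theory.
{\it Fields Inst. Commun.}, 75:255--284, 2015.

\bibitem{BHM} M.~Berti, Z.~Hassainia, and N.~Masmoudi. Time quasi-periodic
vortex patches of Euler equation in the plane. {\it Invent. Math.},
233:1279--1391, 2023.

\bibitem{Bes} N.~Besse. On the waterbag continuum. {\it Arch. Ration. Mech.
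Anal.}, 199:453--491, 2011.

\bibitem{BD1} M.~Buchanan and J.~J. Dorning. Superposition of nonlinear
plasma waves. {\it Phys. Rev. Lett.}, 70:3732, 1993.

\bibitem{BD2} M.~Buchanan and J.~J. Dorning. Near-equilibrium multiple-wave
plasma states. {\it Phys. Rev. E}, 50:1465, 1994.

\bibitem{DZ} L.~Demeio and P.~F. Zweifel. Numerical simulations of perturbed
Vlasov equilibria. {\it Phys. Fluids B}, 2:1252, 1990.

\bibitem{GLPS} F.~Golse, P.-L. Lions, B.~Perthame, and R.~Sentis. Regularity
of the moments of the solution of a transport equation. {\it J. Funct.
Anal.}, 76:110--125, 1988.

\bibitem{Ham} R.~S. Hamilton. The inverse function theorem of Nash and Moser.
{\it Bull. Amer. Math. Soc. (N.S.)}, 7:65--222, 1982.

\bibitem{HD} J.~P. Holloway and J.~J. Dorning. Undamped plasma waves.
{\it Phys. Rev. A}, 44:3856, 1991.

\bibitem{LD} C.~Lancellotti and J.~J. Dorning. Time-asymptotic wave
propagation in collisionless plasmas. {\it Phys. Rev. E}, 68:026406, 2003.

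\bibitem{LZ} Z.~Lin and C.~Zeng. Small BGK waves and nonlinear Landau damping.
{\it Comm. Math. Phys.}, 306:291--331, 2011.

\bibitem{Man} G.~Manfredi. Long-time behavior of nonlinear Landau damping.
{\it Phys. Rev. Lett.}, 79:2815, 1997.

\bibitem{ML} R.~Mastroianni and U.~Locatelli. Computer-assisted proofs of
existence of KAM tori in planetary dynamical models of $\upsilon$-And~b.
arXiv:2311.01938, 2023.

\bibitem{MV} C.~Mouhot and C.~Villani. On Landau damping. {\it Acta Math.},
207:29--201, 2011.

\bibitem{Pom} Ch.~Pommerenke. \"Uber die analytische Kapazit\"at. {\it Arch.
Math.}, 11:270--277, 1960.

\bibitem{Rou} E.~Roulley. Local and global bifurcation of electron-states.
Preprint, 2023.

\bibitem{SZ} D.~Salamon and E.~Zehnder. KAM theory in configuration space.
{\it Comment. Math. Helv.}, 64:84--132, 1989.

\bibitem{Zeh} E.~Zehnder. Generalized implicit function theorems with
applications to some small divisor problems, I. {\it Comm. Pure Appl. Math.},
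28:91--140, 1975.

\end{thebibliography}

\end{document}
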